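\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}

\def\Ascr{\mathcal{A}}
\def\Bscr{\mathcal{B}}
\def\Cscr{\mathcal{C}}
\def\Dscr{\mathcal{D}}
\def\Gscr{\mathcal{G}}
\def\Wscr{\mathcal{W}}
\def\Xscr{\mathcal{X}}
\def\Oscr{\mathcal{O}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\AA{\mathbb{A}}
\def\can{\mathrm{can}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
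\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title[Moving zonotopes and wall-crossing]{Moving zonotopes, wall-crossing and derived categories of quiver moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every wall-crossing between moduli spaces of stable quiver representations gives a fully faithful functor between derived categories, in the direction predicted by Bondal, Orlov and Kawamata. The quiver is arbitrary: it need not be symmetric or framed. The result extends to quasi-BPS categories, to quivers with potential, and to sheaves of any rank on del Pezzo surfaces. The proof replaces the fixed zonotope that governs symmetric quivers and noncommutative Hilbert schemes by one that moves with the Harder--Narasimhan slope.
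\end{abstract}
\maketitle

\section{Introduction}
\subsection{Some results on quiver moduli}\label{sec:results}
We begin with the statements. The link with noncommutative Hilbert schemes, and the idea of the proof, follow in \S\ref{sec:Hmn}. The ground field is $\CC$.

Let $Q$ be a finite quiver, possibly with loops and oriented cycles, and let $d$ be a dimension vector. We write
\[
\eta(e,f)=\sum_{(i\to j)\in Q_1}e_if_j-\sum_{i\in Q_0}e_if_i
\]
for the negative of the Euler form. A \emph{stability parameter} is a linear map $\theta:\ZZ^{Q_0}\to\RR$ with $\theta(d)=0$. A representation of dimension $d$ is $\theta$-semistable if $\theta\le 0$ on all its subrepresentations. Let $\Xscr_\theta$ be the stack of such representations and $M_\theta$ its moduli space \cite{King}.

The \emph{walls} are the hyperplanes $\theta(e)=0$, for $0\le e\le d$ not proportional to $d$. A parameter on no wall is \emph{generic}. If $\theta$ is generic and $d$ is indivisible, then semistable representations are stable and $M_\theta$ is smooth. The anticanonical bundle of the stack of all representations corresponds to the parameter
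\[
\theta_\can=\eta(-,d)-\eta(d,-).
\]

\begin{definition}\label{def:crossing}
A pair $(\theta_-,\theta_+)$ of generic parameters is a \emph{wall-crossing} if they are separated by exactly one wall, and $\theta_\can$ lies on this wall or on the same side of it as $\theta_+$. We denote by $\theta_0$ a general rational point of the common facet of the two chambers.
\end{definition}

Any two adjacent chambers form a wall-crossing in at least one of the two orders. The passage from $M_{\theta_+}$ to $M_{\theta_-}$ is then in the direction of the minimal model program. Bondal, Orlov \cite{BO} and Kawamata \cite{Kawamata} predicted that such a step can only shrink the derived category. This is our main result.

\begin{theorem}[see \S\ref{sec:quivers}]\label{th:main}
Assume that $d$ is indivisible and let $(\theta_-,\theta_+)$ be a wall-crossing. There is a fully faithful functor
\[
\Phi:D^b(M_{\theta_-})\longrightarrow D^b(M_{\theta_+}),
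\]
linear over $M_{\theta_0}$ and with admissible image, which does not change the restriction of a complex to the $\theta_0$-stable locus. If $\theta_\can$ lies on the wall, then $\Phi$ is an equivalence.
\end{theorem}

\begin{corollary}[see \S\ref{sec:flow}]\label{cor:flow}
Assume that $d$ is indivisible.
\begin{enumerate}
\item If $\tau\ge0$ and both $\theta$ and $\theta+\tau\theta_\can$ are generic, then $D^b(M_\theta)$ is an admissible subcategory of $D^b(M_{\theta+\tau\theta_\can})$.
\item All chambers with $\theta_\can$ in their closure give equivalent derived categories. This category contains $D^b(M_\theta)$ as an admissible subcategory for every generic $\theta$.
\end{enumerate}
\end{corollary}

In particular, the derived category of each Fano quiver moduli space of \cite{FRS} contains the derived categories of all the generic moduli spaces for the same $(Q,d)$.

\subsection{Divisible dimension vectors and potentials}
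For arbitrary $d$, the role of $D^b(M_\theta)$ is played by a twisted noncommutative resolution in the style of \cite{SVdB}, also called a quasi-BPS category \cite{PT,BPT}. Let $\delta:\ZZ^{Q_0}\to\RR$ be linear with $\delta(d)\in\ZZ$, and let $\theta$ be generic. We define $\Bscr_\theta(\delta)\subset D^b(\Xscr_\theta)$ as the full subcategory of complexes $F$ with the following property. Whenever $E=E_1\oplus E_2$ is a point of $\Xscr_\theta$, with summands of dimension $e_1,e_2$ (possibly zero), every weight $w$ on the derived fibre $F|_E$ of the group $\CC^\ast$ scaling $E_1$ satisfies
\[
|w-\delta(e_1)|\le \eta(e_1,e_2)/2 .
\]
For indivisible $d$ we have $\Bscr_\theta(0)=D^b(M_\theta)$.

\begin{theorem}[see \S\ref{sec:bps}]\label{th:bps}
Let $d$ and $\delta$ be arbitrary and let $(\theta_-,\theta_+)$ be a wall-crossing. There is a fully faithful functor $\Bscr_{\theta_-}(\delta)\to\Bscr_{\theta_+}(\delta)$, linear over $M_{\theta_0}$. For every potential $W$ on $Q$ it induces a fully faithful functor between categories of matrix factorizations
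\[
\MF(\Bscr_{\theta_-}(\delta),\Tr W)\longrightarrow\MF(\Bscr_{\theta_+}(\delta),\Tr W).
\]
Both functors are equivalences if $\theta_\can$ lies on the wall.
\end{theorem}

For indivisible $d$, the second functor is the embedding proposed by Toda for d-critical flips \cite{Toda1}, in the case of an arbitrary quiver with potential.

\subsection{Sheaves on surfaces}
The proof applies to other moduli problems without obstructions. For a smooth projective surface $S$ with a polarization $H$, let $M_H(d)$ be the moduli space of Gieseker semistable sheaves of numerical class $d$. On $\PP^2$, let $M_{\alpha,\beta}(d)$ be the moduli space for the Bridgeland stability condition with slope function $(\ch_2^\beta-\alpha^2\rk/2)/(c_1-\beta\rk)$.

\begin{theorem}[see \S\ref{sec:surfaces}]\label{th:surfaces}
Let $d$ have positive rank.
\begin{enumerate}
\item Let $H$ and $H'=H-\tau K_S$, with $\tau>0$, be ample $\QQ$-divisors on which $K_S$ has negative degree. Assume that semistable sheaves of class $d$ are stable for both $H$ and $H'$. Then $D^b(M_H(d))$ embeds in $D^b(M_{H'}(d))$.
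\item Let $S=\PP^2$, let $d$ be primitive and let $\beta<c_1(d)/\rk(d)$. If $0<\alpha<\alpha'$ and neither $(\alpha,\beta)$ nor $(\alpha',\beta)$ lies on a wall, then $D^b(M_{\alpha,\beta}(d))$ embeds in $D^b(M_{\alpha',\beta}(d))$.
\end{enumerate}
\end{theorem}

On a del Pezzo surface the ampleness and degree conditions in (1) hold for every ample $H$. In (2), taking $\alpha'\gg0$ embeds all these categories in the derived category of the Gieseker moduli space, for example of the Hilbert scheme of points.

\subsection{The noncommutative Hilbert scheme}\label{sec:Hmn}
Lunts, \v{S}penko and Van den Bergh \cite{LSV} construct tilting bundles on the noncommutative Hilbert scheme $H_{m,n}$ from the lattice points of a zonotope. Their quiver has $m$ loops at a vertex of dimension $n$, and one framing arrow. It is not symmetric, but all destabilizing quotients are supported at the same vertex, so they share one slope. The unstable strata have codimensions $k+(m-1)k(n-k)$, and after the $\rho$-shift these numbers are the widths of a single zonotope.

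At a general wall many slopes occur. The codimensions of the strata then need not fit together in this way, and the polytope which they cut out can have too few lattice points (Appendix \ref{sec:example}). We therefore treat one slope at a time. For each slope $\mu$ we choose a \emph{symmetric} bilinear form $q_\mu$ which agrees with $\eta$ against all classes of slope $\mu$. One may think of it as the Euler form of a virtual symmetric quiver, with its own zonotope. Two facts give the theorem.
\begin{itemize}
\item If the weights of a complex obey the bounds given by $q_\mu$, then so do the weights of its window extension over a stratum of slope $\mu$ (Proposition \ref{prop:extension}).
\item These bounds relax as $\mu$ grows, yet they always stay within the window for the opposite chamber (Lemma \ref{lem:forms}).
\end{itemize}

\begin{remark}
We do not describe the orthogonal complement of $\Phi$. The Kontsevich--Soibelman formula suggests that it is built from the categories $\Bscr_{\theta_-}$ for smaller dimension vectors.
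\end{remark}

\subsubsection{Related work}
Our main tool is the window theorem of Halpern-Leistner \cite{HL} and Ballard, Favero and Katzarkov \cite{BFK}, which grew out of \cite{Teleman,Segal}. It gives embeddings directly when the unstable strata on the two sides of a wall have the same centres, as happens for tori. When $\theta_\can$ lies on the wall the problem is locally symmetric, and the equivalences above are essentially due to Halpern-Leistner and Sam \cite{HLS} and to P\u{a}durariu and Toda \cite{PT}. These works use the zonotopes of \cite{SVdB}. The recent general decompositions in \cite{BPT} also assume quasi-symmetry.

Beyond the symmetric case, embeddings were known for Grassmannian flips \cite{DS,Toda2}, for certain quivers which are symmetric away from one vertex of dimension one \cite{KT}, and for rank two sheaves on rational surfaces \cite{Ballard}. In several of these cases the complement is known too. To our knowledge Theorem \ref{th:main} is new already for a quiver with two vertices, different positive numbers of arrows in the two directions, and a general coprime dimension vector. Counterexamples to the inequality form of Kawamata's conjecture for general varieties have recently been announced \cite{ZZ}.

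\section{Walls}
\subsection{Generalities}\label{sec:generalities}
Let $\Ascr$ be one of the following categories.
\begin{enumerate}
\item[(A)] The $\theta_0$-semistable finite dimensional modules $E$, with $\theta_0(E)=0$, over a quotient of a path algebra.
\item[(B)] The torsion free sheaves on a smooth projective surface which are twisted Gieseker semistable \cite{MW} with a given reduced twisted Hilbert polynomial, together with $0$.
\end{enumerate}
In both cases $\Ascr$ is abelian of finite length and closed under extensions. Subobjects and quotients will be taken in $\Ascr$. The \emph{class} of an object is its dimension vector or its numerical class, and we evaluate linear and bilinear forms on objects through their classes.

Fix a class $d$ and let $\Xscr$ be the stack of objects of $\Ascr$ of class $d$. It is a quotient $R/G$, where $R$ is open in a representation scheme or a Quot scheme and $G$ is a product of general linear groups. Points will always be $\CC$-points. A \emph{factor} is a subquotient of a point of $\Xscr$. Factors have only finitely many classes, and $\Gamma$ denotes the group generated by these. If a quotient module or quotient sheaf of a point of $\Xscr$ has the class of a factor, then it lies in $\Ascr$, by semistability.

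We make two assumptions.
\begin{enumerate}
\item[(H1)] There is a bilinear form $\eta$ on $\Gamma$ such that for all factors $E,E'$
\[
\Ext^2(E,E')=0,\qquad \dim\Ext^1(E,E')-\dim\Hom(E,E')=\eta(E,E').
\]
\item[(H2)] We are given linear maps $a,b:\Gamma\to\RR$ and a number $c\ge0$ such that $a(d)=0$, $b$ is positive on nonzero factors, and
\begin{equation}\label{eq:skew}
\eta(e,f)-\eta(f,e)=c\,\bigl(a(e)b(f)-a(f)b(e)\bigr).
\end{equation}
\end{enumerate}
By (H1) the stack $\Xscr$ is smooth. Let $\Xscr_\pm\subset\Xscr$ be the open substack of objects all of whose subobjects $E'$ satisfy $\pm a(E')\le0$.

Fix a linear map $\delta:\Gamma\to\RR$ with $\delta(d)\in\ZZ$. For $U\subset\Xscr$ open, let $\Dscr(U)$ be the summand of $D^b(U)$ on which scalar automorphisms act with weight $\delta(d)$. All these categories are considered with their dg enhancements. Let $F\in\Dscr(U)$ and let $E=E_1\oplus E_2$ be a point of $U$. If $w$ is a weight on the cohomology of $F|_E$ of the group $\CC^\ast$ scaling $E_1$, we call $w-\delta(E_1)$ an \emph{$E_1$-weight} of $F$. The $E_2$-weights are the negatives of the $E_1$-weights.

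\begin{definition}
For a real bilinear form $q$ on $\Gamma$, let $\Wscr(q,U)\subset\Dscr(U)$ be the full subcategory of those $F$ such that, for every point $E_1\oplus E_2$ of $U$, all $E_1$-weights $u$ of $F$ satisfy
\[
|u|\le q(E_1,E_2)/2 .
\]
Put $\Bscr_\pm=\Wscr(\eta,\Xscr_\pm)$.
\end{definition}

The form $q$ may take negative values. If $q(E_1,E_2)<0$, the condition says that $F|_E=0$. All results in the introduction will follow from the next one.

\begin{theorem}[see \S\ref{sec:proof}]\label{th:general}
Under \textup{(H1)} and \textup{(H2)} there is a full subcategory $\Cscr\subset\Dscr(\Xscr)$ such that restriction gives an equivalence $\Cscr\to\Bscr_-$ and a fully faithful functor $\Cscr\to\Bscr_+$. The latter is an equivalence if $c=0$. The resulting functor $\Phi:\Bscr_-\to\Bscr_+$ is linear over any scheme to which $\Xscr$ maps.
\end{theorem}

A direct summand of a point of $\Xscr_\pm$ is both a subobject and a quotient, so $a$ vanishes on it. Hence $\Bscr_\pm$ does not change when a multiple of $a$ is added to $\delta$. We use this freedom to assume that
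\begin{equation}\label{eq:generic}
\delta(t)\notin\tfrac12\ZZ\quad\text{for every class $t$ of a factor with $a(t)\neq0$.}
\end{equation}

\subsection{The unstable strata}\label{sec:strata}
We stratify $\Xscr\setminus\Xscr_-$ using only the last step of the Harder--Narasimhan filtration. Let $I$ be the finite set of classes $t$ of factors with $a(t)>0$, and put
\[
\mu(t)=a(t)/b(t),\qquad \ell_t=\mu(t)\,b-a .
\]
Choose a total order on $I$ refining the lexicographic order of the pairs $(\mu(t),b(t))$. Let $U_{\le t}\subset\Xscr$ be the locus of objects with no quotient of class $t'>t$, and let $U_{<t}$ be the locus of objects with no quotient of class $t'\ge t$, where $t'\in I$. These loci are open, since quiver Grassmannians and Quot schemes are projective. They increase from $\Xscr_-$ to $\Xscr$. Put $S_t=U_{\le t}\setminus U_{<t}$.

We call $(B,T)$ a \emph{$t$-pair} if $B,T\in\Ascr$ have classes $d-t$ and $t$, if $\ell_t>0$ on all nonzero quotients of $B$, and if $\ell_t\ge0$ on all quotients of $T$. Since $\ell_t(T)=0$, the last condition means that $\ell_t\le0$ on all subobjects of $T$.

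\begin{lemma}\label{lem:pairs}
Let $t\in I$.
\begin{enumerate}
\item For a $t$-pair $(B,T)$ we have $\Hom(B,T)=0$, and $\ell_t$ vanishes on the direct summands of $T$.
\item Let $0\to B\to E\to T\to0$ be exact, with $E\in\Xscr$ and $T$ of class $t$. Then $E\in U_{\le t}$ if and only if $(B,T)$ is a $t$-pair. In that case $B$ is the only subobject of $E$ of class $d-t$.
\item If $(B,T)$ is a $t$-pair and $0\to T\to E\to B\to0$ is a nonsplit extension, then $E\in U_{<t}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The image of a nonzero map $B\to T$ would have both $\ell_t>0$ and $\ell_t\le0$. A summand of $T$ is both a subobject and a quotient of $T$.

(2) Suppose that $E\in U_{\le t}$. Then $\ell_t\ge0$ on all quotients of $E$, in particular on those of $T$. Moreover $\ell_t>0$ on the quotients with $b>b(t)$. For $B'\subsetneq B$ this gives $\ell_t(B/B')=\ell_t(E/B')>0$, so $(B,T)$ is a $t$-pair.

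Conversely, let $(B,T)$ be a $t$-pair. A quotient $E'$ of $E$ is an extension of a quotient of $T$ by a quotient of $B$. So either $\ell_t(E')>0$, or $E'$ is a quotient of $T$ with $\ell_t(E')=0$. In neither case is the class of $E'$ an element of $I$ larger than $t$.

If $B'$ is another subobject of class $d-t$, then $(B',T)$ is also a $t$-pair. By (1) the map $B'\to T$ is zero, so $B'=B$.

(3) Scaling the extension class degenerates $E$ to $B\oplus T$, which lies in the open substack $U_{\le t}$ by (2). So $E\in U_{\le t}$. Suppose that $E$ has a subobject $B'$ of class $d-t$. The kernel and cokernel of $B'\to B$ have the same class. The kernel is a subobject of $T$ and the cokernel is a quotient of $B$. Applying $\ell_t$ shows that both vanish, so the extension splits.
\end{proof}

\begin{lemma}\label{lem:KN}
The closed subset $S_t\subset U_{\le t}$ is a Kempf--Ness stratum in the sense of \cite[Definition 2.2]{HL}. Its centre consists of the objects $B\oplus T$ with $(B,T)$ a $t$-pair. Its cocharacter acts with weight $0$ on $B$ and weight $-1$ on $T$. Its normal space at $B\oplus T$ is $\Ext^1(B,T)$, of dimension $\eta(d-t,t)$.
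\end{lemma}
\begin{proof}
Write $U_{\le t}=R'/G$. Let $V$ be the vector space acted on by $G$, that is, the underlying graded space of $E$ in case (A) and $H^0(E(n))$ with $n\gg0$ in case (B). Split $V=V_B\oplus V_T$ according to the classes $d-t$ and $t$. Let $\lambda$ be the cocharacter with weights $0,-1$ on these summands, and let $P\subset G$ be the stabilizer of $V_B$.

Let $Z\subset R'$ be the open and closed part of the $\lambda$-fixed locus on which the two summands have classes $d-t$ and $t$. Let $Y$ be its attracting locus. Since $R'$ is smooth, $Y$ is smooth and is a bundle of affine spaces over $Z$. By Lemma \ref{lem:pairs}(2), $Y$ is the locus where $V_B$ defines a subobject of class $d-t$. This is immediate in case (A); for case (B) see \cite[Lemma 4.4.3]{HuL}.

Thus $G\times^PY\to R'$ is the relative Grassmannian of subobjects of class $d-t$, and it is projective. By Lemma \ref{lem:pairs}, each nonempty fibre is one point, with tangent space $\Hom(B,T)=0$. So this map is a closed immersion, whose image is the preimage of $S_t$.

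At $E=B\oplus T$, the first order deformations along which $B$ deforms as a subobject form the kernel of the projection $\Ext^1(E,E)\to\Ext^1(B,T)$. So the normal space is $\Ext^1(B,T)$, and $\lambda$ acts on it with weight $-1$. Its dimension is given by (H1).
\end{proof}

We use the window theorem \cite[Theorem 2.10 and Lemma 2.9]{HL} in the following form. Let $S$ be a closed Kempf--Ness stratum in a quotient $U$ of a smooth quasi-projective scheme by a reductive group. Suppose that its cocharacter has weight $n$ on the determinant of the conormal bundle, and fix a set of $n$ consecutive integers. Then restriction is an equivalence from the category of complexes in $D^b(U)$ whose weights along the centre lie in this set, to $D^b(U\setminus S)$.

By \eqref{eq:generic} and Lemma \ref{lem:KN}, the following condition on a complex $F$ is of this type:
\begin{equation}\label{eq:window}
|v|<\eta(d-t,t)/2\quad\text{for all $t$-pairs $(B,T)$ and all $T$-weights $v$ of $F|_{B\oplus T}$.}
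\end{equation}
Let $\Gscr_-\subset\Dscr(\Xscr)$ consist of the complexes satisfying \eqref{eq:window} for all $t\in I$. Nothing in \S\ref{sec:strata} used \eqref{eq:skew}, so we may repeat the construction with $-a$ in place of $a$. This gives a subcategory $\Gscr_+\subset\Dscr(\Xscr)$, defined by conditions \eqref{eq:window} for classes $t$ with $a(t)<0$. Applying the window theorem to one stratum after another, we obtain:

\begin{proposition}\label{prop:window}
The restriction functors $\Gscr_\pm\to\Dscr(\Xscr_\pm)$ are equivalences.
\end{proposition}

\section{Extending a weight bound over a stratum}
\subsection{Two lemmas on weights}
The first lemma says that the bounds defining $\Wscr(q,U)$ imply the bounds given by the support function of a zonotope.

\begin{lemma}\label{lem:grading}
Let $q$ be symmetric, let $F\in\Wscr(q,U)$, and let $E=\bigoplus_{j\in\ZZ}E_j$ be a point of $U$. Let $\CC^\ast$ act with weight $j$ on $E_j$. Then every weight $w$ of $F|_E$ satisfies
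\[
w-\sum_jj\,\delta(E_j)\le\frac12\sum_{j<k}(k-j)\,q(E_j,E_k).
\]
\end{lemma}
\begin{proof}
Lift $w$ to a weight $(w_j)_j$ of $F|_E$ for the torus which scales the $E_j$ separately, and put $u_j=w_j-\delta(E_j)$. Since $\sum_ju_j=0$, the left-hand side equals $\sum_{r\in\ZZ}\sum_{j\ge r}u_j$. The $r$-th inner sum is a $\bigoplus_{j\ge r}E_j$-weight, so it is at most $\frac12\sum_{j<r\le k}q(E_j,E_k)$. Now sum over $r$.
\end{proof}

The second lemma is the familiar Koszul estimate that underlies the window theorem.

\begin{lemma}\label{lem:koszul}
Let $\CC^\ast$ act with weight $\pm1$ on a vector space $N$. Let $F$ be a nonzero equivariant perfect complex on $N$ which is supported at the origin. Then the largest and the smallest weight of $F|_0$ differ by at least $\dim N$.
\end{lemma}
\begin{proof}
Choose the sign of the grading so that $N^\ast$ has degree $1$. The total cohomology of $F$ is a finite dimensional graded space. Let $p\le p'$ be its lowest and highest degree. The fibre $F|_0$ is computed by the Koszul complex with terms $\bigwedge^iN^\ast\otimes F$. In degree $p$ only the term $i=0$ has cohomology, and in degree $p'+\dim N$ only the term $i=\dim N$ has cohomology. So $F|_0$ is nonzero in both degrees.
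\end{proof}

\subsection{The extension property}
The following proposition is the heart of the paper. Along the new stratum the window controls only one cocharacter, but this turns out to control all the others.

\begin{proposition}\label{prop:extension}
Let $t\in I$ and let $q$ be a symmetric bilinear form on $\Gamma$ such that
\begin{equation}\label{eq:exact}
q(e,f)=\eta(e,f)\quad\text{whenever }\ell_t(f)=0.
\end{equation}
Let $F\in\Dscr(U_{\le t})$. Assume that $F$ satisfies \eqref{eq:window} for $t$ and that its restriction to $U_{<t}$ lies in $\Wscr(q,U_{<t})$. Then $F\in\Wscr(q,U_{\le t})$.
\end{proposition}
\begin{proof}
Let $E=E_1\oplus E_2$ be a point of $S_t$. We show that the $E_1$-weights of $F$ are at most $q(E_1,E_2)/2$. The lower bound then follows by exchanging $E_1$ and $E_2$.

We first move to the centre of the stratum. The subobject $B\subset E$ of class $d-t$ is unique, so it is preserved by the automorphisms of $E$. Hence $B=B_1\oplus B_2$ with $B_i\subset E_i$, and $T=E/B=T_1\oplus T_2$ with $T_i=E_i/B_i$. Scaling the two extension classes gives a family of decomposed objects of $U_{\le t}$ over $\AA^1$. Its fibre is $E_1\oplus E_2$ away from $0$ and $(B_1\oplus T_1)\oplus(B_2\oplus T_2)$ at $0$. The pullback of $F$ to $\AA^1$ splits by weights into perfect complexes, and these have closed supports. So every weight occurring away from $0$ also occurs at $0$. We may therefore assume that
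\[
E_i=B_i\oplus T_i,\qquad F|_E\neq0 .
\]

Let $(\CC^\ast)^2$ act on $E$, the first factor scaling $E_1$ and the second scaling $T$. Let $\Pi\subset\RR^2$ be the finite set of its weights on $F|_E$, translated by $-(\delta(E_1),\delta(T))$. Put
\[
h(s)=\max_{(u,v)\in\Pi}(u+sv),\qquad s\in\RR .
\]
This is a convex piecewise linear function. Its slope jumps at $s$ by the difference between the largest and the smallest $v$ among the points $(u,v)\in\Pi$ which realize the maximum.

For $s\in\ZZ$ the cocharacter $(1,s)$ gives $B_1,B_2,T_1,T_2$ the degrees $1,0,1+s,s$. Put $n_{ij}=\dim\Ext^1(B_i,T_j)$. By Lemma \ref{lem:pairs}(1), (H1) and \eqref{eq:exact} we have $n_{ij}=q(B_i,T_j)$. So the right-hand side in Lemma \ref{lem:grading} for this grading is
\[
g(s)=\tfrac12\Bigl(q(B_1,B_2)+q(T_1,T_2)+(n_{11}+n_{22})|s|+n_{12}|s-1|+n_{21}|s+1|\Bigr).
\]
We use this formula to define $g$ for all real $s$. Since $g(0)=q(E_1,E_2)/2$, our task is to prove $h(0)\le g(0)$.

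The slope of $g$ can only change at $s\in\{-1,0,1\}$. There it jumps by $\dim N_s$, where
\[
N_{-1}=\Ext^1(B_2,T_1),\qquad N_0=\bigoplus_{i=1,2}\Ext^1(B_i,T_i),\qquad N_1=\Ext^1(B_1,T_2).
\]
Note that $N_s$ is the subspace of $\Ext^1(B,T)$ fixed by the cocharacter $(1,s)$.

\begin{claim}
If $s\in\{-1,0,1\}$ and $h(s)>g(s)$, then the slope of $h$ jumps at $s$ by at least $\dim N_s$.
\end{claim}

To prove this, consider the universal extension $0\to T\to E_x\to B\to0$, parametrized by $x\in N_s$. It is equivariant for $(\CC^\ast)^2$. By Lemma \ref{lem:pairs}(3) it defines a map $N_s/(\CC^\ast)^2\to U_{\le t}$ which sends every $x\ne0$ into $U_{<t}$. The cocharacter $(1,s)$ acts trivially on $N_s$. So it grades every $E_x$, with graded pieces of the same classes as those of $E$, and it splits the pullback of $F$ by weights.

Let $F'$ be the summand whose translated weight is $h(s)$. The weights of $F'|_0$ are the points of $\Pi$ which realize $h(s)$. In particular $F'\neq0$. For $x\neq0$ we have $F'|_x=0$, by Lemma \ref{lem:grading} on $U_{<t}$ and the inequality $h(s)>g(s)$. The second factor of $(\CC^\ast)^2$ acts on $N_s$ with weight $1$. Lemma \ref{lem:koszul} now proves the claim.

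\medskip

We finish with a maximum principle. For $s\to\pm\infty$ the slope of $g$ is $\pm\frac12\sum n_{ij}=\pm\eta(d-t,t)/2$. By \eqref{eq:window} all slopes of $h$ are strictly smaller than this in absolute value. Hence $h-g$ tends to $-\infty$ in both directions. Let $s_0$ be the largest point where $h-g$ attains its maximum. The slope of $h-g$ strictly decreases at $s_0$, so the slope of $g$ jumps there by strictly more than that of $h$. As $h$ is convex, this forces $s_0\in\{-1,0,1\}$. The claim then gives $h(s_0)\le g(s_0)$. Therefore $h\le g$ everywhere, and in particular at $0$.
\end{proof}

\section{Proof of Theorem \ref{th:general}}\label{sec:proof}
For $\mu\in(0,\infty]$ define a bilinear form on $\Gamma$ by
\begin{equation}\label{eq:q}
q_\mu(e,f)=\eta(e,f)-c\,a(e)\Bigl(b(f)-\frac{a(f)}{\mu}\Bigr).
\end{equation}

\begin{lemma}\label{lem:forms}
The forms $q_\mu$ have the following properties.
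\begin{enumerate}
\item $q_\mu$ is symmetric.
\item $q_{\mu(t)}$ satisfies \eqref{eq:exact} for every $t\in I$.
\item For fixed $e$, the number $q_\mu(e,d-e)$ is weakly increasing in $\mu$.
\item If $a(e)=0$, then $q_\mu(e,d-e)=\eta(e,d-e)$.
\item If $t$ is the class of a factor with $a(t)<0$, then $q_\infty(d-t,t)\le\eta(d-t,t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is a restatement of \eqref{eq:skew}, and (2) and (4) are clear from \eqref{eq:q}. Since $a(d)=0$, we have
\[
q_\mu(e,d-e)=q_\infty(e,d-e)-\frac{c\,a(e)^2}{\mu},\qquad
q_\infty(d-t,t)=\eta(d-t,t)+c\,a(t)\,b(t).
\]
As $c\ge0$, these identities give (3) and (5).
\end{proof}

Let $\Cscr\subset\Gscr_-$ be the full subcategory of complexes whose restriction to $\Xscr_-$ lies in $\Bscr_-$. By Proposition \ref{prop:window}, restriction is an equivalence $\Cscr\to\Bscr_-$. We claim that
\begin{equation}\label{eq:sandwich}
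\Cscr\subset\Wscr(q_\infty,\Xscr)\subset\Gscr_+ .
\end{equation}

Let $F\in\Cscr$. Since $a$ vanishes on the summands of points of $\Xscr_\pm$, Lemma \ref{lem:forms}(4) gives
\begin{equation}\label{eq:ends}
\Bscr_\pm=\Wscr(q_\mu,\Xscr_\pm)\quad\text{for all }\mu\in(0,\infty].
\end{equation}
This proves the first inclusion in \eqref{eq:sandwich} if $I$ is empty. Otherwise we show by induction on $t\in I$ that
\[
F|_{U_{\le t}}\in\Wscr(q_{\mu(t)},U_{\le t}).
\]
We first check that $F|_{U_{<t}}\in\Wscr(q_{\mu(t)},U_{<t})$. For the smallest $t$ we have $U_{<t}=\Xscr_-$, and this is \eqref{eq:ends}. If $t$ has a predecessor $t'$, then $U_{<t}=U_{\le t'}$ and $\mu(t')\le\mu(t)$, so it follows from the induction hypothesis and Lemma \ref{lem:forms}(3). By Lemma \ref{lem:forms}(1) and (2), Proposition \ref{prop:extension} applies and completes the induction step. Taking the largest $t$ and using Lemma \ref{lem:forms}(3) once more, we obtain $F\in\Wscr(q_\infty,\Xscr)$.

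Now let $F\in\Wscr(q_\infty,\Xscr)$, and let $B\oplus T$ be a point of $\Xscr$ such that the class $t$ of $T$ has $a(t)<0$. By Lemma \ref{lem:forms}(1) and (5), the $T$-weights $v$ of $F$ satisfy $|v|\le\eta(d-t,t)/2$. By \eqref{eq:generic} the inequality is strict. So $F\in\Gscr_+$, and \eqref{eq:sandwich} is proved.

By \eqref{eq:sandwich} and Proposition \ref{prop:window}, restriction $\Cscr\to\Dscr(\Xscr_+)$ is fully faithful. By \eqref{eq:sandwich} and \eqref{eq:ends}, it takes values in $\Bscr_+$. Automorphism groups act trivially on the fibres of a perfect complex pulled back from a scheme. Tensoring with such a complex therefore preserves all our weight conditions, which gives the linearity.

Finally assume that $c=0$. Then $q_\infty=\eta$, and (H2) also holds for $-a$. Applying \eqref{eq:sandwich} to $-a$, we see that every object of $\Bscr_+$ is the restriction of some $F\in\Wscr(\eta,\Xscr)\subset\Gscr_-$. Such an $F$ lies in $\Cscr$, so $\Cscr\to\Bscr_+$ is essentially surjective.\qed

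\section{Proofs of the results on quivers}
\subsection{Proof of Theorem \ref{th:bps}}\label{sec:bps}
Let $\Ascr$ be the category of $\theta_0$-semistable representations of $Q$. Hypothesis (H1) holds because path algebras are hereditary.

Let the wall be $\theta(e_0)=0$, and let $L$ be the real plane spanned by $d$ and $e_0$. The class $e$ of a factor satisfies $0\le e\le d$ and $\theta_0(e)=0$. Since $\theta_0$ lies on no other wall, $e\in L$. Thus $\Gamma\subset L$.

Put $a=\theta_+|_L$ and $b(e)=\sum_ie_i$. These form a basis of $L^\ast$. The skew forms on a plane form a line, so \eqref{eq:skew} holds on $L$ for some $c\in\RR$. Taking $f=d$ gives
\[
\theta_\can|_L=c\,b(d)\,\theta_+|_L .
\]
So Definition \ref{def:crossing} says exactly that $c\ge0$, with $c=0$ if and only if $\theta_\can$ lies on the wall. This proves (H2).

On the vectors $0\le e\le d$ outside $L$, the parameters $\theta_-,\theta_0,\theta_+$ have the same nonzero sign. On $L$, the parameter $\theta_\pm$ is a positive multiple of $\pm a$. Hence $\Xscr_\pm=\Xscr_{\theta_\pm}$ and $\Bscr_\pm=\Bscr_{\theta_\pm}(\delta)$. Theorem \ref{th:general}, applied with the map $\Xscr\to M_{\theta_0}$, gives the first functor.

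For the second we use the following description of matrix factorizations. Given a $\CC[z]$-linear dg category $\Bscr$, let
\[
\Bscr^0=\Fun_{\CC[z]}(\Perf(\CC[z]/(z)),\Bscr).
\]
This category is linear over $\CC[\zeta]$, with $\zeta$ of degree $2$, and $\MF(\Bscr,z)$ is obtained from it by inverting $\zeta$. If $\Bscr=D^b(M)$ for a smooth variety $M$, and $z$ acts by a function $f$, then $\Bscr^0$ is the bounded derived category of the derived zero fibre of $f$. Inverting $\zeta$ then gives the usual category of matrix factorizations, up to direct summands \cite[\S3]{Preygel}.

The function $\Tr W$ is pulled back from $M_{\theta_0}$, so $\Phi$ is $\CC[z]$-linear for $z=\Tr W$. Composition with a fully faithful functor is fully faithful on functor categories, and inverting $\zeta$ just tensors the morphism complexes with $\CC[\zeta^{\pm1}]$. So the functor induced on $\MF$ is fully faithful. It is an equivalence whenever $\Phi$ is.\qed

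\subsection{Proof of Theorem \ref{th:main}}\label{sec:quivers}
Take $\delta=0$. Since $\Xscr_{\theta_\pm}$ is a $\CC^\ast$-gerbe over $M_\pm=M_{\theta_\pm}$ and stable objects are indecomposable, $\Bscr_\pm=D^b(M_\pm)$. The $\theta_0$-stable locus lies in $\Xscr_+\cap\Xscr_-$, and $\Phi$ is an extension followed by a restriction. So only admissibility remains to be shown.

The varieties $M_\pm$ are smooth and projective over $\Spec Z$, where $Z$ is the ring of invariants of the representation space, and $\Phi$ is $Z$-linear. Extend $\Phi$ to a coproduct preserving functor between quasi-coherent derived categories, and let $\Psi$ be its right adjoint. For $F\in D^b(M_+)$ and $P\in D^b(M_-)$, the complex
\[
\RHom(P,\Psi F)=\RHom(\Phi P,F)
\]
has finitely generated total cohomology over $Z$. Choose a closed immersion $i:M_-\to\PP^n_Z$ and take $P=i^\ast\Oscr(j)$ for $0\le j\le n$. Beilinson's resolution shows that $i_\ast\Psi F$ is bounded with coherent cohomology, hence so is $\Psi F$. Thus $\Phi$ has a right adjoint on bounded derived categories. The same argument for the functor $P\mapsto\Phi(P^\vee)^\vee$ gives a left adjoint.\qed

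\subsection{Proof of Corollary \ref{cor:flow}}\label{sec:flow}
Translate the segment from $\theta$ to $\theta+\tau\theta_\can$ by a small general vector. Its endpoints stay in their chambers, and it now avoids all intersections of two walls. Each time it crosses a wall, it enters the side which contains $\theta_\can$. Composing the functors of Theorem \ref{th:main} proves (1).

For $\tau\gg0$ the parameter $\theta+\tau\theta_\can$ lies in a chamber with $\theta_\can$ in its closure. Two such chambers are joined by a general segment in a small ball around $\theta_\can$. This segment only crosses walls through $\theta_\can$, and these give equivalences. This proves (2).\qed

\section{Proof of Theorem \ref{th:surfaces}}\label{sec:surfaces}
In both parts we take $\delta=0$ and $\eta=-\chi$. By Riemann--Roch,
\begin{equation}\label{eq:RR}
\eta(e,f)-\eta(f,e)=-K_S\cdot\bigl(c_1(e)\rk(f)-c_1(f)\rk(e)\bigr).
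\end{equation}

\subsection{Change of polarization}
For a rational point $H_0$ of the segment $[H,H']$ and $u\in\QQ$, consider semistability with respect to the lexicographically ordered pair
\[
\left(\frac{H_0\cdot c_1}{\rk},\ \frac{\chi-uK_S\cdot c_1}{\rk}\right).
\]
This is a twisted Gieseker stability, and for $u=0$ it is Gieseker stability for $H_0$. We use the standard finiteness results for walls on surfaces \cite{MW}, which give the following for sheaves of class $d$.
\begin{itemize}
\item Gieseker semistability changes at only finitely many points of $[H,H']$, all rational.
\item For fixed $H_0$, semistability changes at only finitely many values of $u$, all rational.
\item For $\pm u\gg0$ it coincides with Gieseker semistability for $H_0\mp\epsilon K_S$, where $0<\epsilon\ll1$.
\end{itemize}
By assumption, the stacks for $H$ and $H'$ consist of stable sheaves, so they do not change when $u=0$ is slightly perturbed. We can therefore pass from the first to the second by finitely many steps from $(H_0,u_0-\epsilon)$ to $(H_0,u_0+\epsilon)$.

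For one such step let $\Ascr$ be the category of type (B) for $(H_0,u_0)$. Its objects are slope semistable of the same $H_0$-slope, and $K_S\cdot H_0<0$. So $\Ext^2(E,E')=\Hom(E',E\otimes K_S)^\ast=0$, which gives (H1). By \eqref{eq:RR}, (H2) holds with
\[
b=\rk,\qquad a=-K_S\cdot\Bigl(c_1-\frac{c_1(d)}{\rk(d)}\rk\Bigr),\qquad c=1,
\]
and $\Xscr_\pm$ is the semistable stack for $u_0\pm\epsilon$. The category $\Bscr_+$ of each step is the category $\Bscr_-$ of the next. The first and last of these are $D^b(M_H(d))$ and $D^b(M_{H'}(d))$. Composing the functors of Theorem \ref{th:general} proves (1).

\subsection{The projective plane}
It suffices to cross one wall, at $(\alpha_0,\beta)$, and we may assume that there are stable objects of class $d$ just below it. We quote two results of Li and Zhao \cite[\S\S1--2]{LZ}.
\begin{itemize}
\item $\Ext^2$ vanishes between semistable objects of the same phase.
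\item One can move along such a wall, without changing the semistable objects of class $d$ or their factors, to a stability condition coming from an exceptional triple. After a rotation its heart is the module category of a quiver with relations, derived equivalent to $\PP^2$, and its stability is King stability.
\end{itemize}
So we are in case (A), and (H1) holds. Put
\[
b=c_1-\beta\rk,\qquad a=\frac{\rk(d)}{b(d)}\,b-\rk .
\]
Nonzero factors have the same finite slope as $d$, so $b$ is positive on them. By \eqref{eq:RR}, (H2) holds with $c=3$. Increasing $\alpha$ changes the slope function by a positive multiple of $a/b$ plus a constant. Hence $\Xscr_\pm$ is the semistable stack for $\alpha_0\pm\epsilon$. As $d$ is primitive, these stacks consist of stable objects. Theorem \ref{th:general} now gives (2).\qed

\appendix
\section{An example in which the zonotope has to move}\label{sec:example}
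Let $Q$ have vertices $1,2,3$ and let $d=(1,1,1)$. Put $(a_1,a_2,a_3)=(-6,2,4)$, fix $n\ge1$, and draw $n+\max(a_i-a_j,0)$ arrows from $i$ to $j$ for $i\neq j$. We take $\theta_0=0$. Then (H2) holds with $a(e)=\sum a_ie_i$, $b(e)=\sum e_i$ and $c=1$. The nonempty strata of \S\ref{sec:strata} belong to the quotients supported on $\{2\}$, $\{2,3\}$ and $\{3\}$, of slopes $2$, $3$ and $4$.

Let $e$ be the $i$-th coordinate vector. The table lists the widths attached to the splitting $d=e+(d-e)$. In each row $q_\mu$, the boxed entry is the codimension of the stratum of slope $\mu$.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|ccc}
&i=1&i=2&i=3\\ \hline
q_2(e,d-e)&2n-6&\boxed{2n+2}&2n-4\\
q_3(e,d-e)&\boxed{2n}&2n+8/3&2n-4/3\\
q_4(e,d-e)&2n+3&2n+3&\boxed{2n}\\ \hline
\text{window for }\Xscr_+&2n+18&2n+8&2n+12
\end{array}
\]

Suppose one tried to impose the three boxed widths at every point, as one would for a symmetric quiver. At the origin they cut out a hexagon with sides of lattice length $n+1$, $n+1$ and $n-1$. For $\delta$ as in \eqref{eq:generic} it contains $3n^2+2n-1$ lattice points, by \cite[Proposition A.2]{LSV}. The class of a complex in $K_0(\Xscr)$ is determined by its fibre at the origin. So the complexes obeying these bounds span a group of rank at most $3n^2+2n-1$.

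On the other hand, the moduli space of $\Xscr_-$ is a smooth toric variety, projective over an affine toric variety. Its torus fixed points are the spanning trees of $Q$ directed away from the vertex $1$. Its Grothendieck group therefore has rank $n^2+n^2+n(n+2)=3n^2+2n$, and the fixed hexagon is one lattice point short.

\end{document}
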